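# Typical representations of $\mathrm{GL}_n(\mathfrak o)$ for all Bernstein components

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a non-archimedean local field with ring of integers $\mathfrak o$ and residue field of order $q$. We prove that for $q>2$, every irreducible representation of $\mathrm{GL}_n(\mathfrak o)$ that occurs in only one Bernstein component of $\mathrm{GL}_n(F)$ is a Schneider–Zink type. There is no restriction on $n$, on the depth, or on wild ramification. For $q=2$ we determine exactly the components for which this fails. As a consequence we prove the uniqueness of the inertial local Langlands correspondence conjectured by Emerton and Gee.

## 1. Introduction

Let $\mathfrak p$ be the maximal ideal of $\mathfrak o$, and let $k=\mathfrak o/\mathfrak p$ have order $q$ and characteristic $p$. Put $G=\mathrm{GL}_n(F)$ and $K=\mathrm{GL}_n(\mathfrak o)$. All representations are smooth and complex.

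An *inertial class* of $G$ is a formal sum $\mathfrak s=\sum_i r_i[\sigma_i]$ with $r_i\ge1$. The $[\sigma_i]$ are distinct classes, modulo unramified twist, of supercuspidal representations of groups $\mathrm{GL}_{n_i}(F)$, and the degree $\sum r_in_i$ equals $n$. The supercuspidal support of an irreducible representation $\pi$ defines its class $\mathfrak s(\pi)$. An irreducible representation $\tau$ of a compact open subgroup is *$\mathfrak s$-typical* if $\mathfrak s(\pi)=\mathfrak s$ for every irreducible $\pi$ containing $\tau$.

Bushnell and Kutzko [BK2] constructed a type $(J_{\mathfrak s},\lambda_{\mathfrak s})$ for each $\mathfrak s$. Schneider and Zink [SZ, §6] decomposed $\operatorname{Ind}_{J_{\mathfrak s}}^K\lambda_{\mathfrak s}$, for $J_{\mathfrak s}\subset K$ in standard position. Its distinct irreducible constituents $\sigma_{\mathcal P}$ are indexed by the tuples $\mathcal P=(\mathcal P_i)$, where $\mathcal P_i$ is a partition of $r_i$. Each $\sigma_{\mathcal P}$ is $\mathfrak s$-typical and occurs in the tempered representations of class $\mathfrak s$ with monodromy of type $\mathcal P$. Write $\nu(\mathfrak s)$ for the number of tuples $\mathcal P$.

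The *unicity problem* asks whether $K$ has any other $\mathfrak s$-typical representations.

### Previous results

There are no others in the following cases.

* $n=2$ and $q>2$ (Henniart [He]). Henniart also found an extra typical representation for some principal series when $q=2$.
* $\mathfrak s$ is supercuspidal (Paškūnas [Pa]).
* $\mathfrak s$ has depth zero (Nadimpalli [N1]).
* $\mathfrak s$ is a principal series class and $q>3$, or $\mathfrak s$ has Levi subgroup $\mathrm{GL}_{n-1}\times\mathrm{GL}_1$ and $q>2$, or $n=3$ and $q>2$ (Nadimpalli [N2]).

The general non-cuspidal case of positive depth is stated as open in [N2]. For supercuspidal representations of other groups, see [La] and [LN].

### New results

Let $t(\sigma)$ be the number of unramified characters $\chi$ of $F^\times$ with $\sigma\otimes(\chi\circ\det)\cong\sigma$. Call $\mathfrak s=\sum r_i[\sigma_i]$ **exceptional** if $q=2$ and $t(\sigma_i)=1$ for at least two indices $i$.

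**Theorem 1.1.** *Let $F$, $n$ and $\mathfrak s$ be arbitrary.*

1. *If $\mathfrak s$ is not exceptional, in particular if $q>2$, then $K$ has exactly $\nu(\mathfrak s)$ isomorphism classes of $\mathfrak s$-typical representations. They are the $\sigma_{\mathcal P}$.*
2. *If $\mathfrak s$ is exceptional, then $K$ has more than $\nu(\mathfrak s)$ such classes.*

We do not list all the extra representations in case 2.

Emerton and Gee [EG, §4.1] formulate the Breuil–Mézard conjecture using a representation of $K$ attached to each inertial type. They conjecture that it is unique when $p>n$. Its existence is treated in [SZ] and [CEG, §3]. No class is exceptional when $p>n$, so the next statement proves their uniqueness conjecture under a weaker hypothesis.

**Corollary 1.2.** *Let $\mathfrak s$ be non-exceptional. Up to isomorphism, there is at most one irreducible representation $\tau$ of $K$ such that every irreducible $\pi$ containing $\tau$ has class $\mathfrak s$ and a Langlands parameter with zero monodromy.*

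*Proof.* By Theorem 1.1, $\tau\cong\sigma_{\mathcal P}$ for some $\mathcal P$. This occurs in a tempered representation with monodromy of type $\mathcal P$. So all parts of all the $\mathcal P_i$ equal $1$. ∎

### Method

In his work on $\mathrm{SL}_2$, Latham [La] considers the whole conjugacy class of a typical representation of a maximal compact subgroup, which he calls an *archetype*. He eliminates candidates by comparing central characters, and by twisting a type by a character that the candidate cannot detect. The twisting goes back to [He] and [Pa].

We apply these two moves to the member of an archetype that lies closest to a fixed simple character. The resulting alternative, between a parabolic image and an undetectable twist, is modelled on [Pa] and [LN]. For non-cuspidal classes a parabolic image is no contradiction. Instead, Lemma 2.1 turns it into a step that brings the archetype closer. This settles classes with one endo-class, for every $q$ (§3).

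Distinct endo-classes are then combined by a trace identity in the spirit of Glauberman's correspondence [Gl] (§§4–5). Exceptional classes are treated in §6.

### Conventions

We write $G=\mathrm{GL}(V)$, and $K_X$ for the stabiliser of an $\mathfrak o$-lattice $X\subset V$. For a character $\vartheta$ of a compact group, $e_\vartheta$ is the projector onto the $\vartheta$-isotypic subspace $Z^\vartheta$ of a representation $Z$. The trace character of a finite-dimensional $Z$ is $\chi_Z$.

We use two standard facts. Every irreducible representation of a compact open subgroup occurs in some irreducible representation of $G$. Characters of compact open subgroups that occur in the same irreducible representation of an ambient group intertwine in that group.

## 2. Three elementary lemmas

In Lemmas 2.1 and 2.2, $\mathsf G=\mathrm{GL}_m(\mathbb F)$ for a finite field $\mathbb F$. Call a representation *pure* if all its irreducible constituents have the same cuspidal support. For a product of general linear groups, this refers to the sum of the supports of the factors. The centre of $\mathsf G$ acts by scalars on a pure representation.

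**Lemma 2.1.** *Let $\mathsf P\subset\mathsf G$ be the stabiliser of a proper nonzero subspace, with unipotent radical $\mathsf U$. If $Y$ is a representation of $\mathsf P$ and $\operatorname{Ind}_{\mathsf P}^{\mathsf G}Y$ is pure, then $\mathsf U$ acts trivially on $Y$.*

*Proof.* We first note:

$(*)$ If $\mathsf Q=\mathsf M\mathsf N$ is parabolic, $Z$ is any representation of $\mathsf Q$, and $\operatorname{Ind}_{\mathsf Q}^{\mathsf G}Z$ is pure, then $Z|_{\mathsf M}$ is pure.

Indeed, let $\mathsf N^-$ be opposite to $\mathsf N$. The $\mathsf N^-$-invariant functions supported on $\mathsf Q\mathsf N^-$ form a copy of $Z|_{\mathsf M}$ in the Jacquet module $(\operatorname{Ind}_{\mathsf Q}^{\mathsf G}Z)^{\mathsf N^-}$.

Suppose that a character $\xi\neq1$ of $\mathsf U$ occurs in $Y$. Fix a nontrivial additive character $\psi$ of $\mathbb F$. In a suitable basis there are four blocks, of sizes $(a,r,r,b)$ with $r\ge1$ and $a,b\ge0$, such that $\mathsf P$ has type $(a+r,r+b)$ and $\xi(u)=\psi(\operatorname{tr}u_{23})$. The stabiliser $\mathsf P_\xi$ consists of the block upper triangular matrices with $g_{22}=g_{33}$. By Clifford theory, $\operatorname{Ind}_{\mathsf P_\xi}^{\mathsf G}Y^\xi$ embeds in $\operatorname{Ind}_{\mathsf P}^{\mathsf G}Y$, so it is pure.

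Apply $(*)$ with $\mathsf Q$ of type $(a,2r,b)$ and $Z=\operatorname{Ind}_{\mathsf P_\xi}^{\mathsf Q}Y^\xi$. We have $\mathsf Q=\mathsf P_\xi\mathsf M$ and
$$\mathsf P_\xi\cap\mathsf M=\mathrm{GL}_a\times\mathsf T\times\mathrm{GL}_b,\qquad 
\mathsf T=\left\{\begin{pmatrix}g&gx\\0&g\end{pmatrix}\right\}\subset \mathrm{GL}_{2r}.$$
So for some irreducible representation $\delta$ of $\mathrm{GL}_r$, the representation
$$I=\operatorname{Ind}_{\mathsf T}^{\mathrm{GL}_{2r}}\big(\delta(g)\psi(\operatorname{tr}x)\big)$$
is pure.

Suppose $r=1$. Then $I$ contains every generic irreducible representation of $\mathrm{GL}_2(\mathbb F)$ with central character $\delta$. One of these is a constituent of the principal series $\delta\times1$. Another is cuspidal: $\delta$ has $|\mathbb F|+1\geq3$ extensions to the multiplicative group of the quadratic extension of $\mathbb F$, and at most two are Frobenius-invariant. This contradicts purity.

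Suppose $r\ge2$. Apply $(*)$ to $I$ and the parabolic of type $(r,r)$. It shows that the representation of $\mathrm{GL}_r\times\mathrm{GL}_r$ induced from $\delta$ on the diagonal is pure, say with support $c$. This representation contains $\rho_1\boxtimes\rho_2$ exactly when $\rho_2\subset\delta\otimes\rho_1^\vee$. In particular every $\rho_1$ occurs.

Take $\rho_1$ trivial, and then $\rho_1=\rho$ cuspidal. Since $c$ has degree $2r$, it consists of $\rho$ and $r$ copies of the trivial character of $\mathrm{GL}_1$. Now take $\rho_1=\mathrm{St}$, the Steinberg representation. It follows that $\delta\otimes\mathrm{St}$ is a multiple of $\rho$.

But $\mathrm{St}$ restricts to the regular representation of the upper unitriangular group. So $\delta\otimes \mathrm{St}$ has nonzero vectors fixed by that group, whereas $\rho$ has none. ∎

**Lemma 2.2.** *Let $Y\ne0$ be a finite-dimensional pure representation of $\mathsf G$. Suppose that $|\mathbb F|>2$, or that the support of $Y$ does not contain the trivial character of $\mathrm{GL}_1$. Then $\chi_Y(x)\ne0$ for some $x\in\mathsf G$ with $x-1$ invertible.*

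*Proof.* If $|\mathbb F|>2$, take a scalar $x\neq1$.

Otherwise, let $\mathsf G_A$ be the pointwise stabiliser of a subspace $A\subset\mathbb F^m$. Put $\mu(A)=(-1)^a|\mathbb F|^{a(a-1)/2}$, where $a=\dim A$. Möbius inversion on subspaces gives
$$\sum_{\ker(x-1)=0}\chi_Y(x)=\sum_A\mu(A)\,|\mathsf G_A|\,\dim Y^{\mathsf G_A}.$$
For $A\neq\mathbb F^m$, the space $Y^{\mathsf G_A}$ consists of the $\mathrm{GL}(\mathbb F^m/A)$-fixed vectors in a Jacquet module of $Y$. It vanishes by the hypothesis on the support. So the sum equals $\mu(\mathbb F^m)\dim Y\ne0$. ∎

**Lemma 2.3.** *Let $L=L'\oplus L''$ be a lattice in $V=V'\oplus V''$. Put $M=\mathrm{GL}(V')\times\mathrm{GL}(V'')$, and let $N^\pm$ be the two associated unipotent radicals. Let $H\subset K_L$ be a closed subgroup with*
$$H=(H\cap N^-)(H\cap N^+)(H\cap M).$$
*Let $\vartheta$ be a smooth character of $H$, and let $x\in K_L\cap M$ normalise $H$ and $\vartheta$. Suppose that for every $y\in x(H\cap M)$, the map $y-1$ is invertible on $L'$ and topologically nilpotent on $L''$. Then every finite-dimensional representation $\tau$ of $K_L$ satisfies*
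$$\operatorname{tr}(x\mid\tau^{\vartheta})=\operatorname{tr}\big(x\mid\tau^{\vartheta|_{H\cap M}}\big).$$

*Proof.* Reduce modulo a power of $\mathfrak p$ so large that $\tau$ and $\vartheta$ factor through the reduction, and keep the same notation. All groups are now finite. Every element of $H$ is uniquely a product $abm$ with $a\in H\cap N^-$, $b\in H\cap N^+$ and $m\in H\cap M$. Consider the map
$$(H\cap N^-)\times(H\cap N^+)\times x(H\cap M)\longrightarrow xH,\qquad(a,b,y)\mapsto(ab)y(ab)^{-1}.$$

Suppose $(a,b,y)$ and $(a',b',y')$ have the same image. Then $g=(a'b')^{-1}ab$ conjugates $y$ to $y'$. A high power of $y-1$ has image $L'$ and kernel $L''$, and the same holds for $y'-1$. So $g\in H\cap M$. Uniqueness of the factorisation gives $a=a'$, $b=b'$ and $g=1$, hence $y=y'$. The map is therefore injective, and it is bijective by counting.

The function $xh\mapsto\vartheta(h)^{-1}\chi_\tau(xh)$ on $xH$ is invariant under conjugation by $H$, because $x$ normalises $\vartheta$. So its means over $xH$ and over $x(H\cap M)$ agree. These means are the two traces. ∎

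## 3. Classes with one endo-class

### 3.1. Facts on simple characters

We use the notation of [BK1]. Let $\theta\in\mathcal C(\mathfrak A,0,\beta)$ be a *maximal* simple character. Thus $[\mathfrak A,l,0,\beta]$ is a simple stratum, $E=F[\beta]$ has centraliser $B$, and $\mathfrak B=\mathfrak A\cap B$ is a maximal order. The lattice chain of $\mathfrak A$ is $L_i=\varpi_E^iL_0$. Let $\mathfrak P$ be the radical of $\mathfrak A$, and let $\Theta$ be the endo-class of $\theta$ [BH].

We include depth zero. There $\beta=0$, $E=F$, $H^1=J^1=U^1(\mathfrak A)$, and $\theta$ and the representation $\kappa$ below are trivial.

**(S1)** [BK1, §§3.1, 3.3, 5.1, 5.2]. The character $\theta$ is defined on $H^1$, where $H^1\subset J^1\subset U^1(\mathfrak A)$ and $J=U(\mathfrak B)J^1$. It is normalised by $E^\times J$, and its intertwining is $J^1B^\times J^1$. The action on $L_0/L_1$ identifies $J/J^1$ with $\mathsf G=\mathrm{GL}_{k_E}(L_0/L_1)$.

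Fix a $\beta$-extension $\kappa$. It is a representation of $J$ whose restriction to $J^1$ is the unique irreducible representation containing $\theta$. So if $Z$ is a representation of a group $R$ with $J^1\subset R\subset J$, then
$$Z^\theta\cong\kappa\otimes\mathbf K(Z),\qquad \mathbf K(Z):=\operatorname{Hom}_{J^1}(\kappa,Z),$$
where $\mathbf K(Z)$ is a representation of $R/J^1$.

**(S2)** [BK1, §§3.6, 5.1, 5.2]. Let $b\in B^\times$ satisfy $L_1\subsetneq bL_0\subsetneq L_0$. Let $\mathfrak A_1$ be the order of the chain $\{L_i\}\cup\{bL_i\}$, and put $R=U^1(\mathfrak A_1\cap B)J^1$. Then $\operatorname{Ind}_R^{U^1(\mathfrak A_1)}\kappa$ is irreducible and contains ${}^b\theta$.

This is the coherence property of $\beta$-extensions. The representation is also induced from the Heisenberg representation of the transfer of $\theta$ to $\mathfrak A_1$. The same description applies to ${}^b\kappa$, since ${}^b\theta$ has the same transfer.

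**(S3)** Fix an additive character $\psi$ of $F$ that is trivial on $\mathfrak p$ but not on $\mathfrak o$. For $c\in\mathfrak P^{-1}$, let $\psi_c$ be the character $1+x\mapsto\psi(\operatorname{tr}cx)$ of $U^1(\mathfrak A)/U^2(\mathfrak A)$.

There is a field $D\supset F$ in $\operatorname{End}_F(V)$, with $D^\times$ normalising $\mathfrak A$, and a factorisation $\theta=\theta_0\psi_c$ with $c\in\mathfrak P^{-1}$, such that the following hold. Here $C$ is the centraliser of $D$ and $\mathfrak C=\mathfrak A\cap C$.

* (a) We have $U^1(\mathfrak C)\subset H^1$, and $C^\times$ intertwines $\theta_0$. The intertwining of $\theta_0|_{H^1\cap U^2(\mathfrak A)}$ is $\Gamma C^\times\Gamma$, for a subgroup $\Gamma\subset U^1(\mathfrak A)$ normalising $\theta_0$.
* (b) Either $D=E$ and $c=0$, or $\psi_c|_{U^1(\mathfrak C)}$ is the character of a simple stratum $[\mathfrak C,1,0,\delta]$. In the second case $\delta L_{j+1}=L_j$ for all $j$.

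To read this off from [BK1], choose $\gamma$ as follows. If $\beta=0$ or $k_0(\beta,\mathfrak A)<-1$, take $\gamma=\beta$. If $k_0(\beta,\mathfrak A)=-1$ and $l=1$, take $\gamma=0$. Otherwise take a simple stratum $[\mathfrak A,l,1,\gamma]$ equivalent to $[\mathfrak A,l,1,\beta]$. Put $D=F[\gamma]$ and $c=\beta-\gamma$.

For $\gamma=0$, take $\theta_0=1$ and $\Gamma=U^1(\mathfrak A)$. For $\gamma\neq0$, we have $\theta_0\in\mathcal C(\mathfrak A,0,\gamma)$ by (3.2.3), and we take $\Gamma=J^1(\gamma,\mathfrak A)$. Part (a) then follows from (3.3.1) and (3.3.2). The intertwining formula has this simple form by (3.1.10), because $k_0(\gamma,\mathfrak A)\le-2$. Part (b) is (2.4.1).

**(S4)** [SZ, §5], [MS, §5], [SS, §5]. An irreducible representation $\pi$ of $G$ contains $\theta$ if and only if every member of $\mathfrak s(\pi)$ has endo-class $\Theta$. There is a bijection $\mathfrak s\mapsto c(\mathfrak s)$ from such inertial classes to the cuspidal supports of $\mathsf G$, and $\mathbf K(\pi)$ is pure with support $c(\mathfrak s(\pi))$.

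If $\mathfrak s=\sum r_i[\sigma_i]$, then $c(\mathfrak s)=\sum r_i\rho_i$ for distinct cuspidal representations $\rho_i$ of groups $\mathrm{GL}_{d_i}(k_E)$. By [BK1, (6.2.5)],
$$t(\sigma_i)=d_i\,[k_E:k].$$

### 3.2. Twisting a simple character

Let $\chi$ be a nontrivial character of the additive group $L_{i+1}/L_{i+2}$. Each $w\in L_i/L_{i+1}$ gives a character of $U^1(\mathfrak A)/U^2(\mathfrak A)$,
$$\mu_w(h)=\chi\big((h-1)w\big).$$

**Lemma 3.1.** *For some $w$, the characters $\theta\mu_w$ and $\theta$ of $H^1$ do not intertwine in $G$.*

*Proof.* Use (S3). Suppose $g$ intertwines $\theta\mu_w$ with $\theta$. Both characters agree with $\theta_0$ on $H^1\cap U^2(\mathfrak A)$, so $g\in\Gamma y\Gamma$ for some $y\in C^\times$. Since $\Gamma$ normalises both characters, $y$ also intertwines them. Since $y$ intertwines $\theta_0$, it intertwines the restrictions of $\psi_c\mu_w$ and $\psi_c$ to $U^1(\mathfrak C)$. We choose $w$ so that this is impossible.

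Let $\mathfrak Q$ be the radical of $\mathfrak C$, and let $e$ be its period over $\mathfrak o_D$. Fix an additive character $\psi_D$ that is trivial on $\mathfrak p_D$ but not on $\mathfrak o_D$. The characters of $U^1(\mathfrak C)/U^2(\mathfrak C)$ are
$$1+x\mapsto\psi_D(\operatorname{tr}_{C/D}\alpha x),\qquad \alpha\in\mathfrak Q^{-1}/\mathfrak C.$$
Such an $\alpha$ is the same as a family of $k_D$-linear maps
$$\alpha_j:L_{j+1}/L_{j+2}\to L_j/L_{j+1},\qquad j\in\mathbb Z/e.$$

Let $f_\alpha$ be the characteristic polynomial of $\varpi_D\alpha^e$ over $D$, reduced modulo $\mathfrak p_D$. It depends only on $\alpha+\mathfrak C$. Moreover $f_\alpha(0)\ne0$ exactly when all the $\alpha_j$ are bijective. If two such characters intertwine in $C^\times$, then their cosets contain conjugate elements, so their polynomials are equal.

Write $\chi=\psi_D\circ\varphi$, with $\varphi$ a nonzero $k_D$-linear form. Then $\mu_w$ corresponds to the family $\alpha$ with $\alpha_i(v)=\varphi(v)w$ and all other components zero.

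Suppose $D=E$ and $c=0$, so that $e=1$. Choose $w$ with $\varphi(\varpi_Ew)\ne0$. Then $\varpi_E\alpha$ has nonzero trace modulo $\mathfrak p_E$, so $f_\alpha\ne f_0$.

In the other case, $\psi_c$ corresponds to $\delta$, and all the $\delta_j$ are bijective. Choose $v$ with $\varphi(v)=1$, and put $w=-\delta_i(v)$. Then $(\delta+\alpha)_i$ kills $v$. Hence $f_{\delta+\alpha}(0)=0\ne f_\delta(0)$. ∎

### 3.3. Descent

**Theorem 3.2.** *Suppose every member of $\mathfrak s$ has endo-class $\Theta$. Then every $\mathfrak s$-typical representation of $K_{L_0}$ contains $\theta$.*

*Proof.* The group $G$ acts by conjugation on pairs $(X,\tau)$, where $X$ is a lattice and $\tau$ is an $\mathfrak s$-typical representation of $K_X$. We work in the orbit of the given pair. Say that $(X,\tau)$ *meets* a character $\vartheta$ of a compact open subgroup $H$ if $\tau$ contains $\vartheta|_{H\cap K_X}$.

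Put $\Pi=\text{c-Ind}_{K_X}^G\tau=\bigoplus_{g\in G/K_X}g\tau$. For a compact open subgroup $H$, let $\Pi(H)$ be the span of $H\tau$, so that $\Pi(H)\cong\operatorname{Ind}_{H\cap K_X}^H\tau$. We use three observations.

* (i) If $(X,\tau)$ meets $\vartheta$, then $\Pi(H)$ contains $\vartheta$. This is Frobenius reciprocity.
* (ii) If $\tau$ is embedded in a representation of $G$ and $e_\vartheta(g\tau)\ne0$, then $g\cdot(X,\tau)$ meets $\vartheta$. Indeed, $e_\vartheta$ factors through the projector for $\vartheta|_{H\cap K_{gX}}$.
* (iii) Every irreducible representation of a compact open subgroup that occurs in $\Pi$ occurs in an irreducible representation of class $\mathfrak s$.

To see (iii), note that each nonzero Bernstein component of $\Pi$ is finitely generated. It therefore has an irreducible quotient, and that quotient contains $\tau$. So all irreducible subquotients of $\Pi$ have class $\mathfrak s$.

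An irreducible representation containing $\tau$ is spanned by the translates of $\tau$, and it contains $\theta$ by (S4). By (ii), some pair in the orbit meets $\theta$. After scaling we may assume that its lattice lies in $L_0$.

Among the pairs in the orbit that meet $\theta$ and have $X\subset L_0$, choose $(X,\tau)$ with $[L_0:X]$ **minimal**. It suffices to prove $X=L_0$. For then $\tau$ is isomorphic to the given representation, and $H^1\subset K_X$.

Put $W=(X+L_1)/L_1$. Then $W\ne0$, since otherwise translation by $\varpi_E^{-1}$ would lower the index.

*Step 1: $W$ is a $k_E$-subspace.* Put $S=J\cap K_X$, and let $\mathsf S$ be its image in $\mathsf G$. The space $\Pi(J^1)$ is stable under $SJ^1$, and $\Pi(J)=\operatorname{Ind}_{SJ^1}^J\Pi(J^1)$. Therefore
$$\mathbf K(\Pi(J))=\operatorname{Ind}_{\mathsf S}^{\mathsf G}Y,\qquad Y:=\mathbf K(\Pi(J^1)).$$
By (i), $Y\ne0$. By (iii) and (S4), $\operatorname{Ind}_{\mathsf S}^{\mathsf G}Y$ is pure.

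In particular $k_E^\times$ acts on it by scalars, and so preserves the subspace $Y$. This forces $k_E^\times\subset\mathsf S$. As $W$ is stable under $\mathsf S$, it is a $k_E$-subspace.

*Step 2: $W=L_0/L_1$.* Suppose not. Let $\mathsf P\supset\mathsf S$ be the stabiliser of $W$, with unipotent radical $\mathsf U$. By Lemma 2.1, $\mathsf U$ acts trivially on $\operatorname{Ind}_{\mathsf S}^{\mathsf P}Y$. Thus $\mathsf U\subset\mathsf S$, and $\mathsf U$ acts trivially on $Y$.

By Step 1, $X+L_1$ is an $\mathfrak o_E$-lattice. Write it as $bL_0$ with $b\in B^\times$, and take $\mathfrak A_1$ and $R$ as in (S2). The group $R$ is the preimage of $\mathsf U$ in $J$. So $\Pi(J^1)^\theta=\kappa\otimes Y$ contains $\kappa|_R$.

Now $\Pi(J^1)\subset\Pi(U^1(\mathfrak A_1))$. By Frobenius reciprocity and (S2), the latter space contains ${}^b\theta$. By (ii), $u\cdot(X,\tau)$ meets ${}^b\theta$ for some $u\in U^1(\mathfrak A_1)$. Hence $b^{-1}u\cdot(X,\tau)$ meets $\theta$.

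Since $u$ stabilises $bL_0\supset X$, we have $b^{-1}uX\subset L_0$ and
$$[L_0:b^{-1}uX]=[bL_0:X]<[L_0:X].$$
This contradicts minimality.

*Step 3: $X=L_0$.* If $X\cap L_i$ surjects onto $L_i/L_{i+1}$ for all $i\ge0$, then $X=L_0$. Suppose this fails. By Step 2, there is an $i\geq 0$ such that surjectivity holds at $i$ and fails at $i+1$.

Choose a nontrivial character $\chi$ of $L_{i+1}/L_{i+2}$ that is trivial on the image of $X\cap L_{i+1}$. Take $w$ as in Lemma 3.1, and represent it by an element of $X\cap L_i$. For $h\in H^1\cap K_X$ we have $(h-1)w\in X\cap L_{i+1}$, so $\mu_w(h)=1$.

Thus $(X,\tau)$ also meets $\theta\mu_w$. By (i) and (iii), some irreducible representation of class $\mathfrak s$ contains $\theta\mu_w$. It contains $\theta$ as well, by (S4). So these two characters intertwine, contrary to the choice of $w$. ∎

## 4. The standard typical representations

Now let $\mathfrak s$ be arbitrary. Group its members by endo-class:
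$$\mathfrak s=\mathfrak s_1+\dots+\mathfrak s_h,$$
where the members of $\mathfrak s_j$ have endo-class $\Theta_j$ and the $\Theta_j$ are distinct.

We need the following facts on semisimple characters of general linear groups. The theory is due to Stevens [St1, §3], [St2, §5]. For general linear groups it holds in every residue characteristic; see [Da, §7], [Sk] and [HKSS, §§3–4].

**(T1)** There is a semisimple character $\theta\in\mathcal C(\Lambda,0,\beta)$ with splitting $V=\bigoplus V_j$, where $\dim V_j=\deg\mathfrak s_j$, whose block restrictions $\theta_j$ have endo-classes $\Theta_j$ [Sk, Theorem 7.2].

Write $F[\beta]=\prod E_j$. By transfer, we may choose $\Lambda$ as follows. Take $\mathfrak o_{E_j}$-lattices $L^j\subset V_j$ and a common multiple $e$ of the ramification indices $e_j=e(E_j/F)$. Put
$$\Lambda(i)=\bigoplus_j\varpi_{E_j}^{\lceil ie_j/e\rceil}L^j.$$
Each $\theta_j$ is then a maximal simple character of $G_j=\mathrm{GL}(V_j)$. We attach a subscript $j$ to the corresponding objects of §3. Put $L=\Lambda(0)$, $K=K_L$ and $M=\prod G_j$.

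**(T2)** The character $\theta$ is defined on $H^1$. Here $H^1\subset J^1\subset U^1(\Lambda)$ are normal subgroups of a group $J=(J\cap M)J^1\subset K$, and $J$ normalises $\theta$. The intersections of these three groups with $M$ are $\prod H^1_j$, $\prod J^1_j$ and $\prod J_j$.

The groups $H^1$ and $J^1$ have Iwahori decompositions for every parabolic subgroup with a Levi factor containing $M$, and $\theta$ is trivial on the unipotent parts. On $G_1\times\mathrm{GL}(V_2\oplus\dots\oplus V_h)$, the character $\theta$ restricts to $\theta_1\otimes\theta'$, where $\theta'$ is a semisimple character for the sum of the remaining blocks.

**(T3)** The intertwining of $\theta$ is $J^1B^\times J^1$, where $B^\times=\prod\operatorname{Aut}_{E_j}(V_j)\subset M$.

**(T4)** The group $J^1/H^1$ is abelian, and the pairing $\theta([x,y])$ on it is nondegenerate.

We derive the consequences we need; the arguments are standard. Fix opposite parabolic subgroups $P=MU$ and $P^-=MU^-$.

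**Lemma 4.1.** *Taking $(J^1\cap U)$-fixed vectors is an equivalence from $\theta$-isotypic representations of $J$ to $(\bigotimes\theta_j)$-isotypic representations of $J\cap M$.*

*Proof.* By (T2), the image of $J^1\cap U$ in $J^1/H^1$ is orthogonal to the image of $J^1\cap P$. The same holds for $U^-$ and $P^-$. So by (T4), the images of $J^1\cap U$ and $J^1\cap U^-$ are in perfect duality.

The group $H_P=H^1(J^1\cap U)$ is normal in $J$. Let $\theta_P$ be the extension of $\theta$ to $H_P$ that is trivial on $J^1\cap U$. By the duality, $J^1\cap U^-$ permutes the extensions of $\theta$ to $H_P$ transitively, and the stabiliser of $\theta_P$ in $J$ is $H_P(J\cap M)$. Since $H_P\cap M=H^1\cap M$, Clifford theory gives the claim. ∎

Let $\kappa$ be the representation of $J$ corresponding to $\bigotimes\kappa_j$. By Lemma 4.1 and (S1), the irreducible representations of $J$ containing $\theta$ are the $\kappa\otimes\rho$, without repetition. Here $\rho=\bigotimes\rho_j$ runs over the irreducible representations of $J/J^1=\prod\mathsf G_j$.

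Let $\mathcal R(\mathfrak s)$ be the set of $\rho$ for which each $\rho_j$ has support $c(\mathfrak s_j)$. The irreducible representations of a finite general linear group with given cuspidal support are indexed by tuples of partitions of its multiplicities. So (S4) gives $|\mathcal R(\mathfrak s)|=\nu(\mathfrak s)$.

**Lemma 4.2.** *Let $\pi$ be an irreducible representation of $G$ containing $\kappa\otimes\rho$. Then $\mathfrak s(\pi)=\mathfrak s$ if and only if $\rho\in\mathcal R(\mathfrak s)$.*

*Proof.* By (T2) and (T3), the intertwining of $\theta$ lies in $(J^1\cap U)P^-(J^1\cap U)$. Its intersection with $U$ is therefore $J^1\cap U$. So $e_\theta ue_\theta=0$ for $u\in U\setminus J^1$.

Let $v\in\pi^\theta$ be fixed by $J^1\cap U$. For any compact open subgroup $U'\supset J^1\cap U$ of $U$, we get
$$e_\theta\int_{U'}uv\,du=\operatorname{vol}(J^1\cap U)\,v.$$
Hence $(\pi^\theta)^{J^1\cap U}$ injects into the Jacquet module $\pi_U$.

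It follows that some irreducible subquotient $\bigotimes\pi_j$ of $\pi_U$ contains $\bigotimes(\kappa_j\otimes\rho_j)$. We have $\mathfrak s(\pi)=\sum\mathfrak s(\pi_j)$. By (S4), the members of $\mathfrak s(\pi_j)$ have endo-class $\Theta_j$, and $c(\mathfrak s(\pi_j))$ is the support of $\rho_j$. The claim follows from the injectivity of $c$. ∎

**Proposition 4.3.** *Exactly $\nu(\mathfrak s)$ isomorphism classes of $\mathfrak s$-typical representations of $K$ contain $\theta$.*

*Proof.* The intertwining of $\theta$ in $K$ is $J^1(K\cap B^\times)J^1=J$. By Mackey's formula, $\tau(\rho)=\operatorname{Ind}_J^K(\kappa\otimes\rho)$ is irreducible and $\tau(\rho)^\theta\cong\kappa\otimes\rho$. So the $\tau(\rho)$ are the irreducible representations of $K$ containing $\theta$, without repetition. By Lemma 4.2, $\tau(\rho)$ is $\mathfrak s$-typical exactly when $\rho\in\mathcal R(\mathfrak s)$. ∎

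## 5. Proof of Theorem 1.1(1)

Call an index $j$ *bad* if $k_{E_j}=\mathbb F_2$ and $c(\mathfrak s_j)$ contains the unique irreducible representation of $\mathrm{GL}_1(\mathbb F_2)$. If $q>2$, no index is bad. If $q=2$, then by (S4) the class $\mathfrak s_j$ involves exactly one $[\sigma]$ with $t(\sigma)=1$ when $j$ is bad, and none otherwise. Thus **$\mathfrak s$ is exceptional if and only if at least two indices are bad.**

**Theorem 5.1.** *If $\mathfrak s$ is not exceptional, then every $\mathfrak s$-typical representation $\tau$ of $K$ contains $\theta$.*

*Proof.* We use induction on $h$. The case $h=1$ is Theorem 3.2. Let $h\ge2$, and number the blocks so that the index $1$ is not bad.

Put $V'=\bigoplus_{j>1}V_j$ and $\mathfrak s'=\sum_{j>1}\mathfrak s_j$. The class $\mathfrak s'$ is not exceptional. Let $M'=G_1\times\mathrm{GL}(V')$, and choose a parabolic subgroup $M'N$. Write $N_0=N\cap K$ and $K\cap M'=K_1\times K'$.

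For irreducible representations $\pi_1$ of $G_1$ and $\pi'$ of $\mathrm{GL}(V')$, let $\pi_1\times\pi'$ be the parabolically induced representation. The Iwasawa decomposition gives
$$\operatorname{Hom}_K(\tau,\pi_1\times\pi')=\operatorname{Hom}_{K_1\times K'}(\tau^{N_0},\pi_1\boxtimes\pi').\tag{1}$$
Let $\tau_1\boxtimes\tau'$ be any irreducible constituent of $\tau^{N_0}$. Since $\tau$ is typical, (1) shows that
$$\tau_1\subset\pi_1\ \text{ and }\ \tau'\subset\pi'\quad\Longrightarrow\quad\mathfrak s(\pi_1)+\mathfrak s(\pi')=\mathfrak s.\tag{2}$$
Fixing one of $\pi_1,\pi'$ and varying the other, we see that $\tau_1$ and $\tau'$ are each typical for some class.

Consider the space
$$Z=(\tau^{N_0})^{\theta_1\otimes\theta'}.$$
As a representation of $J_1$, it has the form $\kappa_1\otimes Y$ for a representation $Y$ of $\mathsf G_1$.

*The representation $Y$ is nonzero.* The representation $\tau$ occurs in an irreducible representation of class $\mathfrak s$. That representation is a subquotient of some $\pi_1\times\pi'$ with $\mathfrak s(\pi_1)=\mathfrak s_1$ and $\mathfrak s(\pi')=\mathfrak s'$. By (1) and (2), $\tau^{N_0}$ has a constituent $\tau_1\boxtimes\tau'$ with $\tau_1$ typical for $\mathfrak s_1$ and $\tau'$ typical for $\mathfrak s'$. By induction, these contain $\theta_1$ and $\theta'$ respectively.

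*The representation $Y$ is pure with support $c(\mathfrak s_1)$.* Let $\tau_1\boxtimes\tau'$ be any constituent contributing to $Z$, and choose an irreducible $\pi_1\supset\tau_1$. It contains $\theta_1$, so all members of $\mathfrak s(\pi_1)$ have endo-class $\Theta_1$. By (2), $\mathfrak s(\pi_1)$ is a subsum of $\mathfrak s$, and its degree is $\dim V_1$. Hence it equals $\mathfrak s_1$. Now apply (S4).

*Comparison of traces.* The index $1$ is not bad, so Lemma 2.2 gives $\bar x\in\mathsf G_1$ with $\bar x-1$ invertible and $\chi_Y(\bar x)\ne0$. Since $\kappa_1|_{J^1_1}$ is irreducible, $\kappa_1(J_1^1)$ spans the endomorphisms of $\kappa_1$. So $\bar x$ has a lift $x_1\in J_1$ with $\chi_{\kappa_1}(x_1)\ne0$. Put $x=(x_1,1)\in J\cap M'$. Then
$$\operatorname{tr}(x\mid Z)=\chi_{\kappa_1}(x_1)\chi_Y(\bar x)\ne0.$$

Let $y\in x(H^1\cap M')$. On each quotient $\varpi_{E_1}^iL^1/\varpi_{E_1}^{i+1}L^1$, the map $y-1$ acts as $\bar x-1$. So it is invertible on $L^1$. It is topologically nilpotent on $L\cap V'$, because $H^1\subset U^1(\Lambda)$.

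Lemma 2.3 therefore applies to $(H^1,\theta)$. It also applies to the group $(H^1\cap M')N_0$, with the character $\theta_1\otimes\theta'$ extended trivially on $N_0$. These two pairs have the same restriction to $M'$. Hence
$$\operatorname{tr}(x\mid\tau^\theta)=\operatorname{tr}\big(x\mid\tau^{\theta_1\otimes\theta'}\big)=\operatorname{tr}(x\mid Z)\ne0.$$
In particular $\tau^\theta\ne0$. ∎

By Theorem 5.1 and Proposition 4.3, a non-exceptional class has exactly $\nu(\mathfrak s)$ typical representations of $K$. The $\nu(\mathfrak s)$ representations $\sigma_{\mathcal P}$ are typical and distinct, so they are all of them. This proves Theorem 1.1(1).

## 6. Proof of Theorem 1.1(2)

Let $\mathfrak s$ be exceptional, and number the blocks so that the indices $1$ and $2$ are bad. By Proposition 4.3, it suffices to find an $\mathfrak s$-typical representation of $K$ that does not contain $\theta$.

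For $j=1,2$, choose a nonzero linear form $\ell_j:L^j/\varpi_{E_j}L^j\to\mathbb F_2$. Put
$$X=\{(v_j)\in L:\ \ell_1(v_1)=\ell_2(v_2)\}.$$
This lattice has index $2$ in $L$ and projects onto every $L^j$. So it is not the direct sum of its intersections with the $V_j$. It lies between $\Lambda(1)$ and $\Lambda(0)$, so $J^1$ stabilises it.

For $j=1,2$, let $\mathsf P_j\subset\mathsf G_j=\mathrm{GL}_{m_j}(\mathbb F_2)$ be the stabiliser of $\ker\ell_j$. Since the field is $\mathbb F_2$, this parabolic subgroup fixes $\ell_j$ itself. Hence the preimage $S\subset J$ of
$$\mathsf P_1\times\mathsf P_2\times\prod_{j>2}\mathsf G_j$$
lies in $K_X$.

For $j=1,2$, the index $j$ is bad. So the Levi quotient $\mathrm{GL}_{m_j-1}\times\mathrm{GL}_1$ of $\mathsf P_j$ has an irreducible representation $Y_j$ with support $c(\mathfrak s_j)$. For $j>2$, take any irreducible representation $Y_j$ of $\mathsf G_j$ with support $c(\mathfrak s_j)$. Put $Y=\bigotimes Y_j$. Then $\operatorname{Ind}_S^J(\kappa\otimes Y)$ is a sum of representations $\kappa\otimes\rho$ with $\rho\in\mathcal R(\mathfrak s)$.

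Let $\tau$ be an irreducible constituent of $\operatorname{Ind}_S^{K_X}(\kappa\otimes Y)$. It contains $\theta$. If an irreducible $\pi$ contains $\tau$, then $\operatorname{Hom}_S(\kappa\otimes Y,\pi)\ne0$. So $\pi$ contains some $\kappa\otimes\rho$ with $\rho\in\mathcal R(\mathfrak s)$. By Lemma 4.2, $\tau$ is $\mathfrak s$-typical.

Choose $g\in G$ with $gL=X$. Then ${}^{g^{-1}}\tau$ is an $\mathfrak s$-typical representation of $K$. Suppose it contains $\theta$. Then $\tau$ contains both $\theta$ and ${}^g\theta$, so $yg$ intertwines $\theta$ for some $y\in K_X$.

By (T3), $yg=ubu'$ with $u,u'\in J^1$ and $b\in B^\times$. Since $J^1$ stabilises both $L$ and $X$,
$$X=u^{-1}ygL=bL=\bigoplus_j bL^j.$$
This contradicts the fact that $X$ does not split along the $V_j$. So ${}^{g^{-1}}\tau$ does not contain $\theta$, which proves Theorem 1.1(2). ∎
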